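\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\Uo}{\mathrm U(1)}
\newcommand{\Ph}{\mathrm{Ph}}
\newcommand{\BM}{\mathcal{BM}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}

\title{A complete invariant for two-dimensional Fermionic SPT phases with on-site finite group symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
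\maketitle

\begin{abstract}
We prove that the stable SPT phases of two-dimensional Fermion systems with an on-site finite group symmetry $G$ form a group isomorphic to the Pontryagin dual of $\Omega_3^{\rm Spin}(BG)$. For quantum spin systems the same proof gives $H^3(G,\Uo)$.
\end{abstract}

\section{Introduction}

A symmetry protected topological (SPT) state is a symmetric state which can be deformed into a product state, possibly at the cost of breaking the symmetry \cite{GW1}. In two dimensions, the SPT phases with a finite on-site symmetry $G$ are conjectured to be classified by $H^3(G,\Uo)$ for spin systems \cite{CGLW}, and by the dual of three-dimensional spin bordism for Fermions \cite{KTTW,BM,WG}.

For spin systems, invariants were constructed by Ogata \cite{O2} and Sopenko \cite{S}. For Fermions, Ogata \cite{O} constructed an invariant with values in a set $\mathcal{PD}_0(G)$, whose coefficients are doubled compared with the conjecture. She later removed the doubling under an additional CRT symmetry \cite{O3}. Kubota \cite{K} obtained an undoubled index from his construction of Kitaev's $\Omega$-spectrum. These works do not show that states with the same index lie in the same phase. The closest result in that direction is due to Bols, De Roeck, De Wilde and Carvalho \cite{BDDC}. They prove completeness for spin states prepared by a finite-depth circuit commuting with the symmetry, and leave the general case open. In this paper we prove the conjectured classification for both Fermions and spins, with no such assumption.

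We first fix the setting. Further notation is in Appendix \ref{notasec}.

\begin{defn}
A \emph{system} assigns to each $x\in\Z^2$ a $\Z_2$-graded Hilbert space $\cH_x$, a representation of $G$ on it by even unitaries, and an even $G$-invariant unit vector $\Omega_x$. We require $\sup_x\dim\cH_x<\infty$. It is a \emph{spin system} if every $\cH_x$ is purely even.
\end{defn}

Let $\A_X$ be the graded tensor product of the $B(\cH_x)$, $x\in X$, and $\A=\A_{\Z^2}$. We write $\beta_g$ for the action of $G$, and $\Theta_X$ for the automorphism which is the grading on $\A_X$ and the identity on $\A_{X^c}$. The \emph{vacuum} $\omega_0$ is the product state given by the $\Omega_x$. For finite $X$, $p_X$ is the projection onto $\Omega_X=\bigotimes_{x\in X}\Omega_x$, and $q_X=1-p_X$. Two systems are \emph{stacked} by taking graded tensor products site by site.

An \emph{interaction} is a family of even self-adjoint elements $\Phi(X,t)\in\A_X$, with $X$ finite, each piecewise continuous in $t\in[0,1]$, such that
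\begin{equation}\label{bounds}
\sup_{x,t}\sum_{X\ni x}(1+\operatorname{diam}X)^k\|\Phi(X,t)\|<\infty\quad\text{for every }k.
\end{equation}
Its time-one evolution $\alpha$ is a \emph{locally generated automorphism} (LGA). We always remember the interaction, and call the numbers \eqref{bounds} the \emph{bounds} of $\alpha$. Products and inverses of LGAs are generated by concatenating and reversing interactions. We write $\alpha^Y$ for the LGA generated by the terms with $X\subset Y$. An LGA is \emph{symmetric} if all its terms are $\beta$-invariant.

A \emph{circuit} $E$ is a formal product of finitely many layers of even unitary gates, with disjoint supports of bounded diameter in each layer. It defines an LGA $\Ad E$, and we put $E\cdot\omega=\omega\circ\Ad E^*$. Equality of circuits means equality of automorphisms. A circuit is \emph{symmetric} if every gate is $\beta$-invariant. It is a \emph{symmetric entangler} if only the automorphism $\Ad E$ is required to commute with $\beta$.

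We use the stable equivalence of Kapustin, Sopenko and Yang \cite{KSY}.

\begin{defn}
An \emph{SPT state} is a $\beta$-invariant state $\omega_0\circ\alpha$ with $\alpha$ an LGA. Two SPT states are \emph{stably equivalent}, $\omega\sim\omega'$, if they are related by a symmetric LGA after each is stacked with the vacuum of some system. Here isomorphic systems are identified. The classes $[\omega]$ form a commutative monoid $\Ph(G)$ under stacking, written additively.
\end{defn}

A homomorphism $\varphi:H\to G$ induces $\varphi^*:\Ph(G)\to\Ph(H)$.

\section{Main result}

We first describe the group of values. A cochain of degree $n$ is a $G$-invariant function on $G^{n+1}$. For $\Z_2$-valued $2$-cochains, abbreviating $g_i$ to $i$,
\[
(\kappa\cup\kappa')(01234)=\kappa(012)\kappa'(234),\qquad
(\kappa\cup_1\kappa')(0123)=\kappa(023)\kappa'(012)+\kappa(013)\kappa'(123).
\]
Consider pairs $(c,\kappa)\in C^3(G,\Uo)\times Z^2(G,\Z_2)$ with $dc=(-1)^{\kappa\cup\kappa}$, and the product
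\begin{equation}\label{product}
(c,\kappa)(c',\kappa')=\bigl(cc'(-1)^{\kappa\cup_1\kappa'},\kappa+\kappa'\bigr).
\end{equation}
The supercohomology group $\SH(G)$ of Gu and Wen \cite{GW2} is the quotient by the pairs
\begin{equation}\label{null}
\bigl(d\sigma\,(-1)^{m\cup dm},\,dm\bigr),\qquad \sigma\in C^2(G,\Uo),\quad m\in C^1(G,\Z_2).
\end{equation}
Put $\BM(G)=\operatorname{Hom}(\Omega_3^{\rm Spin}(BG),\Uo)$. We need the following facts from Brumfiel and Morgan \cite[Theorems 1.1, 1.2, Propositions 2.1, 3.8]{BM}. The group $\SH(G)$ is finite abelian, $\BM(\Z_2)\cong\Z_8$, and there are natural exact sequences
\begin{gather}
0\to H^3(G,\Uo)\to\SH(G)\to H^2(G,\Z_2),\label{seq1}\\
0\to\SH(G)\to\BM(G)\to H^1(G,\Z_2)\to0.\label{seq2}
\end{gather}

\begin{thm}\label{main}
For every finite group $G$ there is an isomorphism
\[
h:\Ph(G)\to\BM(G),
\]
natural in $G$. In particular, two SPT states are stably equivalent if and only if they have the same index $h$. Every value is attained by a state prepared from the vacuum by a circuit.
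\end{thm}

\begin{cor}\label{hamcor}
On the set $\mathcal P_{SL\beta}$ of gapped interactions of \cite{O}, the index of the ground state is a $\BM(G)$-valued invariant of the classification $\sim_\beta$. It determines the ground state up to stable equivalence.
\end{cor}

\begin{thm}\label{spin}
If only spin systems are allowed, the monoid of stable equivalence classes of SPT states is isomorphic to $H^3(G,\Uo)$.
\end{thm}

Both theorems also hold with LGAs replaced by circuits throughout, which is the setting of \cite{BDDC} (Remark \ref{exact}). We do not prove that two interactions with the same index are joined by a gapped path of \emph{finite-range} interactions: the equivalence we produce uses ancillas and rapidly decaying tails.

\begin{rem}
The doubling in \cite{O} loses information. Let $G=\Z_2$. If the $H^1$-component $a$ of that invariant is nonzero, the doubled coefficient modules are coinduced, so their higher cohomology vanishes. Hence $\mathcal{PD}_0(\Z_2)$ has only one class with $a\ne0$. If $a=0$, the two copies of the data can be chosen equal, which leaves at most four values. Thus the invariant of \cite{O} takes at most five values, whereas there are eight phases.
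\end{rem}

The main step is to bring an arbitrary SPT state to a normal form. We put $G$-valued control variables on a coarse triangular lattice, and let them select which of the conjugates $\beta_g\alpha\beta_g^{-1}$ is used to undo the state locally. This operation is symmetric. It leaves entanglement only along a honeycomb network, which we remove first on the edges and then at the junctions. The three obstructions met along the way are the three layers of $\BM(G)$. The errors caused by tails are removed at the end by a Newton iteration. The use of controls reverses the decorated domain wall construction \cite{CLV} and Kitaev's sigma model construction of SPT states (see \cite{GJ}).

Section \ref{autosec} contains the Newton iteration. Section \ref{splitsec} treats the split property and the $H^1(G,\Z_2)$-valued index. Model states are introduced in Section \ref{modelsec}, and the reduction to them is carried out in Section \ref{redsec}. Section \ref{majsec} constructs the remaining phases and completes the proofs.

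\section{Automorphic equivalence}\label{autosec}

The letter $f$ denotes a nonincreasing function which decays faster than every power. It may change from line to line.

\begin{lem}\label{LR}
Suppose that the interactions of two LGAs $\alpha,\alpha'$ agree on all subsets of the ball $B(x,r_x)$, for each $x\in X$. Then
\[
\|\alpha^{\pm1}(A)-\alpha'^{\pm1}(A)\|\le\|A\|\sum_{x\in X}f(r_x),\qquad A\in\A_X,
\]
where $f$ depends only on the bounds of $\alpha,\alpha'$.
\end{lem}
\begin{proof}
For the dynamics $\tau$ of an interaction, even $b\in\A_Z$ and every $k$, the Lieb--Robinson bound \cite{NSY} reads
\[
\|[\tau(A),b]\|\le C_k\|A\|\|b\|\sum_{x\in X}\sum_{z\in Z}(1+|x-z|)^{-k}.
\]
Insert this into Duhamel's formula. A set $Z$ on which the interactions differ contains a point $y$ with $|x-y|>r_x$. Summing first over $Z\ni y,z$ and then over $z$, we see from \eqref{bounds} that $x$ contributes at most $C_k'\|A\|\sum_{|x-y|>r_x}(1+|x-y|)^{-k}$, for $k\geq3$.
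\end{proof}

\begin{lem}\label{ham}
After sites are grouped into $2\times2$ blocks, the ground state of each $\Phi\in\mathcal P_{SL\beta}$ is an SPT state. If $\Phi\sim_\beta\Phi'$, their ground states are stably equivalent.
\end{lem}
\begin{proof}
In \cite{O} each site carries the same real orthogonal representation of $G$ on an even number of Majorana operators. Two neighbouring sites therefore carry the realification of a complex representation. On its Fock space $G$ acts linearly by even unitaries and fixes the vacuum. The reference product state of \cite{O} has the same parity on both horizontal pairs in a block. So it is even on the block, and is obtained from the vacuum by on-site even gates.

By \cite[Theorem 3.1]{O}, ground states along a gapped path are related by the quasi-adiabatic evolution, whose interaction is $\beta$-invariant if the path is. This interaction has stretched exponential decay \cite{MO,O2}, so it satisfies \eqref{bounds}.
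\end{proof}

The next observation is also used in \cite{BDDC}.

\begin{lem}\label{entangler}
Conjugation by a symmetric entangler preserves symmetric LGAs and symmetric circuits. For symmetric entanglers $E,E'$ on the same system,
$[EE'\cdot\omega_0]=[E\cdot\omega_0]+[E'\cdot\omega_0]$.
\end{lem}
\begin{proof}
For the first claim, conjugate each term or gate. Let $S$ be the on-site swap of two copies of the system. Then $E'\otimes E'^*=(E'\otimes1)S(E'\otimes1)^*S$ is a symmetric circuit, and $EE'\otimes1=(E\otimes E')(E'\otimes E'^*)$.
\end{proof}

We shall consider constructions depending on a length $L\to\infty$. The systems may depend on $L$. We write $\psi_L\approx\psi_L'$ if, for every $R$, the restrictions to $B(x,RL)$ have norm distance tending to $0$ uniformly in $x$. The following is the main proposition of this section.

\begin{prop}\label{newton}
Fix an LGA $\alpha$. Let $\psi_L=W_L\cdot((\omega_0\circ\alpha)\otimes\omega_0)$, where $W_L$ is a circuit of range $O(L)$ on a stacked system. Suppose that $\psi_L$ is $\beta$-invariant and $\psi_L\approx\omega_0$. Then for all large $L$ there is a symmetric LGA $\gamma$ with $\psi_L\circ\gamma=\omega_0$.
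\end{prop}

The proof is an iteration of KAM type, in the spirit of \cite{BHM}, but it acts on states. Divide $\Z^2$ into squares of side $\ell$. In the rest of this section $x,y,z$ denote such squares, and $N(x)$ is the $3\times3$ array centred at $x$.

\begin{lem}\label{step}
There is a universal constant $C$ with the following property. Let $\psi$ be a pure even $\beta$-invariant state and $\delta\le1/10$. Suppose that for all $x$ and all $b\in\A_{N(x)^c}$,
\begin{equation}\label{cluster}
\psi(q_x)\le\delta^2,\qquad|\psi(q_xb)-\psi(q_x)\psi(b)|\le\delta^4\|b\|.
\end{equation}
Then there is a nine-layer symmetric circuit $U$, with gates $\exp(k_x^*-k_x)$, $k_x\in\A_{N(x)}$, $\|k_x\|\le\delta$, such that $(U\cdot\psi)(q_y)\le(C\delta^2)^2$ for all $y$.
\end{lem}
\begin{proof}
Let $\Psi$ be the GNS vector. Put $N=N(x)$, and let $\varrho_N$ be the density matrix of $\psi$ on $N$. The operator $a_x=q_x\varrho_Np_N$ is even and invariant, and $\|a_x\|\le\delta$.

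Write the GNS space as $\cH_N\otimes\cK$ and $p_N\Psi=\Omega_N\otimes\eta$. Then $\|\eta\|^2\ge1-9\delta^2$. Let $Q$ be the projection of $\cK$ onto $\eta^\perp$. It is even and lies in the weak closure of $\A_{N^c}$, and $\|Q\Psi\|\le3\delta$. By \eqref{cluster} and Kaplansky's density theorem, $\|Qq_x\Psi\|^2\le10\delta^4$. Hence
\begin{equation}\label{first}
a_x\Psi=\|\eta\|^2(1-Q)q_x\Psi=q_x\Psi+O(\delta^2).
\end{equation}
Also by \eqref{cluster},
\begin{equation}\label{far}
q_xq_z\Psi=O(\delta^2)\qquad\text{if }z\notin N(x).
\end{equation}

Fix a total order on the squares and put $k_x=\bigl(\prod_{z\in N(x),\,z<x}p_z\bigr)a_x$. Arrange the gates in nine layers according to $x$ modulo $3$. Only boundedly many gates enter $U^*q_yU$, so
\[
U^*q_yU=q_y+\sum_{x\in N(y)}[q_y,k_x^*-k_x]+O(\delta^2).
\]
Since $k_x^*=k_x^*q_x$, we have $k_x^*\Psi=O(\delta^2)$. Likewise $(k_x^*-k_x)q_y\Psi=O(\delta^2)$. With \eqref{first} this gives
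\[
U^*q_yU\Psi=q_y\Psi-\sum_{x\in N(y)}q_yq_x\prod_{z\in N(x),\,z<x}p_z\,\Psi+O(\delta^2).
\]
By \eqref{far}, we may replace $N(x)$ by $N(y)$ in the product at a cost of $O(\delta^2)$. The sum then equals $q_y\Psi$, because it is the decomposition according to the first excited square in $N(y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{newton}]
Consider a state obtained from $(\omega_0\circ\alpha)\otimes\omega_0$ by any circuit of range at most $\ell/4$. Let $Y$ be the $\ell/2$-neighbourhood of a square $x$. The state $\omega_0\circ\alpha^Y\alpha^{Y^c}$ is a product across $Y$. Comparing with it by Lemma \ref{LR}, we obtain the second inequality in \eqref{cluster} with $f(\ell)$ in place of $\delta^4$. This $f$ depends only on $\alpha$.

Choose an integer $\ell_0$ of order $L$, at least eight times the range of $W_L$, and put $\ell_n=300^n\ell_0$. Let $\delta_0$ be the larger of $f(\ell_0)^{1/4}$ and $\sup_x\psi_L(q_x)^{1/2}$, the supremum being over squares of side $\ell_0$. Put
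\[
\delta_{n+1}=\max\{300C\delta_n^2,\ f(\ell_{n+1})^{1/4}\}.
\]
For large $L$ we have $\delta_0\le\min\{1/10,1/(600C)\}$. Then $\delta_n\le\delta_0$ and $\delta_n\to0$. For every $\theta>0$ we eventually have $\delta_{n+1}\le\max\{\theta\delta_n,f(\ell_{n+1})^{1/4}\}$. Hence $\delta_n=O(\ell_n^{-k})$ for every $k$.

Apply Lemma \ref{step} successively at the scales $\ell_n$, obtaining circuits $U_n$. Before step $n$ the accumulated range is at most $\ell_0/8+27\sum_{m<n}\ell_m\le\ell_n/4$. Thus \eqref{cluster} holds with $\delta_n$ by induction, and the states converge to $\omega_0$. Run $U_n$ during the time interval $[1-2^{-n},1-2^{-n-1}]$. Its terms have norm $O(2^n\delta_n)$ and diameter at most $3\ell_n$. So the resulting interaction is invariant and satisfies \eqref{bounds}, and it generates the required $\gamma$.
\end{proof}

\section{Split property and the $H^1(G,\Z_2)$-valued index}\label{splitsec}

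\subsection{Cutting a wall}

For any state $\phi$ and any region $K$,
\begin{equation}\label{vac}
\|\phi|_K-\omega_0|_K\|\le2\Bigl(\sum_{x\in K}\phi(q_x)\Bigr)^{1/2}.
\end{equation}

\begin{lem}\label{pure}
Let $\phi$ be an even state and $\chi$ a pure even state on $\A_K$, with $\|\phi|_K-\chi\|\le\delta<1$. Then $\|\phi-\chi\otimes\phi'\|\le2\sqrt\delta$ for an even state $\phi'$ on $\A_{K^c}$. If $\phi$ is pure, $\phi'$ can be chosen pure.
\end{lem}
\begin{proof}
Let $e$ be the image of the support projection of $\chi$ in the GNS representation of $\phi$, and let $\Psi$ be the GNS vector. Then $eAe=\chi(A)e$ for $A\in\A_K$, and $\|e\Psi\|^2\ge1-\delta$. Being even, $e$ commutes with $\A_{K^c}$. Take the state of the vector $e\Psi/\|e\Psi\|$.
\end{proof}

Let $\phi$ be pure and even. We say that a region $C$ \emph{splits} $\phi$ if, outside some finite set, $\phi$ is at distance less than $1$ from a product of even states across $C$. Then $\phi$ and $\phi\circ\Theta_C$ are equivalent, by Lemma \ref{disjoint}. So $\Theta_C$ is implemented in the GNS representation by a unitary $\Gamma_C$. It is unique up to a phase, hence homogeneous.

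\begin{defn}
We denote the parity of $\Gamma_C$ by $\nu(\phi,C)\in\Z_2$.
\end{defn}

This number is additive under stacking and under disjoint unions of regions. It vanishes for finite $C$ and for $C=\Z^2$. The next lemma is one half of the dichotomy of \cite{M,BO,O}.

\begin{lem}\label{dichotomy}
If $C$ splits $\phi$, the following are equivalent.
\begin{description}
\item[(a)] $\nu(\phi,C)=0$.
\item[(b)] $\phi|_C$ is not disjoint from some pure even state.
\item[(c)] $\phi$ is equivalent to a product of pure even states across $C$.
\end{description}
In this case $\phi|_C$ is quasi-equivalent to a pure even state.
\end{lem}
\begin{proof}
Let $\pi$ be the GNS representation and $\Gamma$ its grading. Condition (c) implies (b) and the last sentence.

Assume (b), and let $\pi_1$ be the corresponding graded irreducible representation of $\A_C$. The central projection of $\pi(\A_C)''$ belonging to $\pi_1$ is even. It therefore commutes with $\pi(\A_{C^c})$, and so equals $1$. The grading unitary of $\pi_1$ now gives an even element of $\pi(\A_C)''$ implementing $\Theta_C$. This proves (a).

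Assume (a), and choose $\Gamma_C$ self-adjoint. Let $\mathcal E$ be the tensor product of the even parts of $\A_C$ and $\A_{C^c}$. Averaging over $\Theta_C$ and $\Theta_{C^c}$ gives $\pi(\mathcal E)''=\{\Gamma,\Gamma_C\}'$. So $\mathcal E$ acts irreducibly on a nonzero joint eigenspace of $\Gamma$ and $\Gamma_C$. By Lemma \ref{disjoint}, $\pi$ is contained in the GNS representation of a product of even states. On $\mathcal E$ the latter is an ordinary tensor product of two representations.

An irreducible subrepresentation of a tensor product is a tensor product of irreducible representations. (The commutant is the tensor product of the commutants, and the atomic part of a tensor product is the tensor product of the atomic parts.) Hence the eigenspace contains a vector whose state is a product on $\mathcal E$. This state is pure and invariant under $\Theta_C$ and $\Theta_{C^c}$. It is therefore a product of pure even states on $\A$, which proves (c).
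\end{proof}

A \emph{wall} $\mathfrak w$ is a finite union of rays with distinct directions. A \emph{wall state} is a state $\phi=\omega_0\circ\gamma$, with $\gamma$ an LGA, such that $\phi(q_x)\le f(\dist(x,\mathfrak w))$. A sector $C$ is \emph{transversal} if its boundary rays have directions different from those of $\mathfrak w$. Half-planes count as sectors.

\begin{lem}\label{split}
Let $\phi$ be a wall state, $C$ a transversal sector, and $o$ a point. Outside $B(o,\ell)$, the state $\phi$ is within $\delta(\ell)$ of a product of even states across $C$, where $\delta(\ell)\to0$. If $\mathfrak w$ and $\partial C$ are perpendicular lines through $o$, then $\delta$ depends only on $f$ and the bounds of $\gamma$.
\end{lem}
\begin{proof}
There is $c>0$ such that, for large $\ell$, every $x\notin B(o,\ell)$ is at distance at least $c|x-o|$ from $\mathfrak w$ or from $\partial C$. Let $X_1$ consist of the points of the first kind, and $X_2$ of the remaining ones. By \eqref{vac} and Lemma \ref{pure}, $\phi$ is close to $\omega_0|_{X_1}\otimes\phi|_{X_1^c}$. By Lemma \ref{LR}, $\phi|_{X_2}$ is close to the restriction of the product state $\omega_0\circ\gamma^C\gamma^{C^c}$. Both errors are controlled by sums $\sum_{|x-o|>\ell}f(c|x-o|)$.
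\end{proof}

As in the one-dimensional classification \cite{KSY}, a local unitary then cuts the wall.

\begin{lem}\label{cut}
In the perpendicular case of Lemma \ref{split}, suppose that $\nu(\phi,C)=0$. Put $B=B(o,\ell)$ and $n=\dim\cH_B$. Add an ancilla $\C^{n|n}$ at one site of $B\cap C$ and at one site of $B\setminus C$. Then there is an even unitary $u$ supported in $B$ such that $u\cdot(\phi\otimes\omega_0)$ is within $O(\delta(\ell)^{1/2})$ of a product of pure even states across $C$.
\end{lem}
\begin{proof}
Write $\delta=\delta(\ell)$. By Lemma \ref{dichotomy}(c), the GNS space is $\cK_1\otimes\cH_B\otimes\cK_2$, where $\cK_1,\cK_2$ carry graded irreducible representations of the two sides outside $B$. Choose the gradings so that the GNS vector is even. Its reduced density matrix $\varrho$ on $\cK_1\otimes\cK_2$ has rank at most $n$. It is within $3\delta$ of the product $\varrho_1\otimes\varrho_2$ of its marginals. So the $n$ largest eigenvalues of $\varrho_1\otimes\varrho_2$ have sum at least $1-3\delta$, and the same is true of each $\varrho_i$.

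Truncate $\varrho_i$ to $n$ homogeneous eigenvectors and normalize. Purify the result by an even vector, using the ancilla on the same side. The product of these two vectors and $\Omega_B$ is an even purification of a density matrix within $O(\delta)$ of $\varrho$. Uhlmann's theorem, applied in each parity sector, gives $u$.
\end{proof}

\subsection{The index}

A \emph{preparation} of a state $\psi$ is an LGA $\alpha$ with $\psi=\omega_0\circ\alpha$. Divide the plane into regions $Y_i$, and choose preparations $\alpha_i$ of $\psi$ from a fixed finite list. The \emph{patched state} is
\begin{equation}\label{patch}
\phi=\psi\circ\Bigl(\prod_i\alpha_i^{Y_i}\Bigr)^{-1}.
\end{equation}
For $x\in Y_i$, Lemma \ref{LR} compares $\phi(q_x)$ with $\psi(\alpha_i^{-1}(q_x))=0$. Thus $\phi(q_x)\le f(\dist(x,\partial Y_i))$.

Suppose that, outside a bounded set, the regions are separated by the rays of a wall. Then $\phi$ is a wall state. Let $\mathfrak r$ be one of the rays, with preparations $\alpha$ on its right and $\alpha'$ on its left. Let $C$ be a transversal sector containing the direction of $\mathfrak r$ and that of no other ray.

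We claim that $\nu(\phi,C)$ depends only on $\mathfrak r,\alpha,\alpha'$. A transversal sector containing no direction of the wall has $\nu=0$, by \eqref{vac} and Lemma \ref{dichotomy}(b). So $C$ may be narrowed. On a narrow sector, two patched states with the same $\mathfrak r,\alpha,\alpha'$ are arbitrarily close outside a finite set, by Lemma \ref{LR}. The claim follows from Lemmas \ref{disjoint} and \ref{dichotomy}. Denote the value by $\nu_{\mathfrak r}(\alpha,\alpha')$.

The values on all rays of a patched state add up to $\nu(\phi,\Z^2)=0$. With two rays this gives $\nu_{\mathfrak r}(\alpha,\alpha')=\nu_{\mathfrak r'}(\alpha',\alpha)$ whenever the directions differ. So the value does not depend on the ray and is symmetric in $\alpha,\alpha'$. With three rays we get
\begin{equation}\label{nucocycle}
\nu(\alpha,\alpha')+\nu(\alpha',\alpha'')=\nu(\alpha,\alpha'').
\end{equation}
If $\psi$ is an SPT state with preparation $\alpha$, then $\alpha_g=\beta_g\alpha\beta_g^{-1}$ is another preparation.

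\begin{prop}\label{aindex}
The formula $a_\psi(g)=\nu(\alpha,\alpha_g)$ does not depend on $\alpha$. It defines a natural homomorphism $a:\Ph(G)\to H^1(G,\Z_2)$, and $\nu(\alpha_g,\alpha_k)=a_\psi(g^{-1}k)$.
\end{prop}
\begin{proof}
Since $\beta_g$ is on-site and graded, $\nu(\alpha_g,\alpha'_g)=\nu(\alpha,\alpha')$. Together with \eqref{nucocycle}, this gives independence of $\alpha$, the last formula, and $a_\psi(gk)=a_\psi(g)+a_\psi(k)$. Naturality and additivity under stacking follow from the definition, and the vacuum has index $0$.

Let $\gamma$ be an LGA and $Y$ the left half-plane. Patch the preparations $\alpha\gamma^Y$ and $\alpha'\gamma^Y$ of $\psi\circ\gamma^Y$ along the horizontal axis. By Lemma \ref{LR}, the value on the right ray is $\nu(\alpha,\alpha')$, and the value on the left ray is $\nu(\alpha\gamma,\alpha'\gamma)$. So these are equal. If $\gamma$ is symmetric, then $(\alpha\gamma)_g=\alpha_g\gamma$, including the interactions. Hence $a_{\psi\circ\gamma}=a_\psi$.
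\end{proof}

\section{Model states}\label{modelsec}

Triangulate the plane by equilateral triangles of side $L\ge10$, with one family of lines horizontal. Translate it so that no lattice site lies on an edge of the triangulation or of the dual honeycomb. Colour the vertices $0,1,2$, with adjacent vertices coloured differently, and order every simplex by colour. For a triangle $t=(t_0,t_1,t_2)$, its edges are $t_{01},t_{12},t_{02}$. We put $\epsilon_t=1$ if it is ordered counterclockwise, and $\epsilon_t=-1$ otherwise. The \emph{star} of a vertex consists of the vertex and its six neighbours. A degree of freedom attached to a simplex is placed at a lattice site nearest to its centre.

\subsection{Controlled circuits}

Attach to each vertex $v$ a \emph{control} $\ell^2(S_v)$, where $S_v$ is a finite free $G$-set. It is purely even, and its vacuum is the uniform superposition. Unless stated otherwise, $S_v=G$. We write $s=(s_v)$ for a configuration, and $s_\Delta$ for its restriction to a simplex $\Delta$. The rest of the system is the \emph{target}.

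A \emph{controlled circuit} $E$ has gates of the form $\sum_s|s\rangle\langle s|\otimes u(s)$, where $u(s)$ depends on finitely many nearby $s_v$. It gives a circuit $E(s)$ on the target for each $s$. If $s,s'$ differ at finitely many vertices, cancelling equal gates defines a local even unitary
\[
T(s',s)=E(s')E(s)^*,\qquad T(s'',s')T(s',s)=T(s'',s).
\]
We call these unitaries \emph{flips}. They are determined by $\Ad E$. They are \emph{tight} if a flip at a single vertex depends only on the values of $s,s'$ on its star.

For a pure even target state $\phi$, put $\phi_s=E(s)\cdot\phi$, and define the \emph{amplitudes} $\phi_{s',s}(b)=\phi_s(T(s',s)^*b)$. If $s,s'$ are configurations on a finite set $\Lambda$ of vertices, then
\begin{equation}\label{amp}
\bigl(E\cdot(\omega_0\otimes\phi)\bigr)\bigl(|s'\rangle\langle s|\otimes b\bigr)
=\prod_{v\in\Lambda}|S_v|^{-1}\int\phi_{s'r,\,sr}(b)\,dr,
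\end{equation}
where $r$ is a uniformly distributed configuration outside $\Lambda$. The amplitudes are continuous in $r$, so they and the state determine each other.

\subsection{Diagonal circuits}

For an abelian group $A$, let $\cD(A)$ be the group of tight $A$-valued cocycles $\lambda(s',s)$. Let $C^k(A)$ be the product, over the $k$-simplices $\Delta$, of the groups of $A$-valued functions of $s_\Delta$. It has the simplicial coboundary $d$. Define $\int:C^2(A)\to\cD(A)$ by
\[
\Bigl(\int\varphi\Bigr)(s',s)=\sum_t\epsilon_t\bigl(\varphi_t(s')-\varphi_t(s)\bigr).
\]
For $A=\Uo$ this is the flip of the diagonal circuit $\prod_t\varphi_t^{\epsilon_t}$, and we identify the two. Put $\cD=\cD(\Uo)$.

\begin{lem}\label{resolution}
The sequence $0\to A\to C^0(A)\to C^1(A)\to C^2(A)\to\cD(A)\to0$ is exact.
\end{lem}
\begin{proof}
We use the M\"obius inversion of the Hammersley--Clifford theorem. Fix a base configuration $s^\emptyset$. Let $s^{I'}$ agree with $s$ on $I'$ and with $s^\emptyset$ elsewhere. For $\lambda\in\cD(A)$ and a finite nonempty set $I$ of vertices, put
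\begin{equation}\label{mobius}
\lambda_I(s)=\sum_{I'\subset I}(-1)^{|I\setminus I'|}\lambda(s^{I'},s^\emptyset).
\end{equation}
This belongs to the group $F_I$ of functions of $s_I$ which vanish when any coordinate has its base value. If $I$ contains two nonadjacent vertices, the terms cancel in groups of four, by tightness. Hence
\[
\lambda(s',s)=\sum_{I\text{ a simplex}}\bigl(\lambda_I(s')-\lambda_I(s)\bigr),\qquad \cD(A)\cong\prod_{I\text{ a simplex}}F_I.
\]
Similarly, the functions of $s_\Delta$ form the group $A\oplus\bigoplus_{\emptyset\ne I\subset\Delta}F_I$.

The sequence thus decomposes as a product. The constants give the augmented cochain complex of the plane, which is exact. A simplex $I$ gives the $F_I$-valued cochains on the simplices containing $I$. This is the cochain complex of a disc relative to its boundary. Its only cohomology is $F_I$ in degree $2$, detected by $\sum_t\epsilon_t$.
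\end{proof}

\begin{rem}\label{approxcocycle}
For a flip at $v$, this proof uses only boundedly many values of $\lambda$, at configurations which differ from $s^\emptyset$ within the star of $v$. Suppose that a tight $\Uo$-valued $\lambda$ satisfies the cocycle identity only up to $\delta$, on configurations differing within a star. Then \eqref{mobius}, for simplices $I$, defines an element of $\cD$ whose single-vertex flips are within $O(\delta)$ of those of $\lambda$.
\end{rem}

\begin{lem}\label{descent}
The following hold. The explicit formulas refer to the case $S_v=G$.
\begin{description}
\item[(i)] Every $n\in C^2(\Z_2)^G$ with $\int n=0$ has the form $n_t=\kappa(s_t)+(dm)_t$, with $\kappa\in Z^2(G,\Z_2)$ and $m\in C^1(\Z_2)^G$.
\item[(ii)] $\cD^G/\int C^2(\Uo)^G\cong H^3(G,\Uo)$. A cocycle $c$ corresponds to $\prod_tc(1,s_t)^{\epsilon_t}$.
\item[(iii)] $H^1(G,\cD)\cong H^4(G,\Uo)$. A cocycle $w$ corresponds to $g\mapsto\prod_tw(1,g,s_t)^{\epsilon_t}$.
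\end{description}
\end{lem}
\begin{proof}
The actions on the $S_v$ are free. So each $C^k(A)$ is a product of coinduced modules and has no higher cohomology. Dimension shifting in Lemma \ref{resolution} gives the isomorphisms in (ii) and (iii). It also identifies $(\ker\int)^G/dC^1(A)^G$ with $H^2(G,A)$.

For $S_v=G$, evaluation on ordered simplices maps the standard resolution $\mathrm{Map}(G^{k+1},A)$ to this one, and induces the identity on cohomology. In additive notation, cocycles satisfy $c=d(c(1,\cdot))$ and $w(1,\cdot)-w(g,\cdot)=d(w(1,g,\cdot))$. These identities give the formulas, up to an overall sign which we absorb in the isomorphism.
\end{proof}

The elements of $\int C^2(\Uo)^G$ are symmetric circuits. A cocycle of any finite range becomes tight on a coarser triangulation, if the controls in each dual hexagon are merged into one. The isomorphisms in (ii) and (iii) then apply to it.

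\begin{lem}\label{compare}
Let two controlled circuits act on the vacuum and give the same target state $\phi_s$ for every $s$. Then their amplitudes differ by a unique $\Uo$-valued cocycle of finite range. Thus the two states differ by a diagonal circuit.
\end{lem}
\begin{proof}
The quotient of the two flips fixes the pure state $\phi_s$, so it acts on the GNS vector by a phase. These phases form a cocycle. The flips, and the restriction of $\phi_s$ to their support, depend only on nearby values of $s$.
\end{proof}

\subsection{Supercohomology states}

We now construct circuits for the states of \cite{CGLW,GW2}; compare \cite{EF}. The hopping operators are adapted from \cite{CKR}.

Attach to each triangle a Fermion mode with trivial $G$-action, Majorana operators $\gamma_t,\gamma_t'$, and parity $P_t$. For an edge $e$ between triangles $t,t'$, put $J_e=\pm i\gamma_t\gamma_{t'}$ if $e$ has colours $01$ or $12$, and $J_e=\pm i\gamma'_t\gamma'_{t'}$ if it has colours $02$. For a finitely supported $\Z_2$-valued $1$-cochain $\xi$, put
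\[
J(\xi)=\prod_{e:\,01}J_e^{\xi(e)}\prod_{e:\,12}J_e^{\xi(e)}\prod_{e:\,02}J_e^{\xi(e)}\prod_tP_t^{\xi(t_{02})}.
\]
This operator changes the occupation of $t$ by $d\xi(t)$. Two hopping operators anticommute exactly when their edges are $t_{01}$ and $t_{12}$ for some $t$. Therefore
\begin{equation}\label{Jmult}
J(\xi)J(\xi')=(-1)^{\sum_t[\xi'(t_{01})\xi(t_{12})+\xi(t_{02})d\xi'(t)]}J(\xi+\xi').
\end{equation}

Let $1_v$ be the indicator of a vertex. In $J(d1_v)$ each triangle at $v$ contributes $\gamma_t^2$ or $\gamma_t\gamma_t'P_t$, so $J(d1_v)$ is a scalar. Its square is $1$ by \eqref{Jmult}. Changing the sign of $J_e$ changes this scalar at both ends of $e$. Working along each horizontal line, we can therefore arrange $J(d1_v)=1$ for all $v$. By \eqref{Jmult} and the Leibniz rule, for every finitely supported $0$-cochain $y$,
\begin{equation}\label{Jgauge}
J(\xi+dy)=(-1)^{\sum_ty(t_0)\,d\xi(t)}J(\xi).
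\end{equation}

If the cochains are local functions of $s$, then $J(\xi)$ is a controlled circuit. The identities \eqref{Jmult} and \eqref{Jgauge} remain valid as identities of circuits, by truncation to large finite regions. For $\xi\in C^1(\Z_2)$, \eqref{Jmult} shows that the flips of $J(\xi)$ are tight, and that a flip at $v$ is supported on the triangles at $v$.

For a pair $(c,\kappa)$ and $g\in G$, define
\[
\xi_g(e)=\kappa(g,s_e),\qquad E_g(c,\kappa)=\prod_tc(g,s_t)^{\epsilon_t}\,J(\xi_g).
\]
Then $d\xi_g(t)=\kappa(s_t)$, and $\beta_k$ maps $E_g$ to $E_{kg}$. We have $\xi_g=\xi_1+dy$ with $y(v)=\kappa(1,g,s_v)$. Hence \eqref{Jgauge} gives
\begin{equation}\label{Sigma}
J(\xi_g)=\Sigma_gJ(\xi_1),\qquad\Sigma_g=\prod_t(-1)^{(\kappa\cup\kappa)(1,g,s_t)}.
\end{equation}
On the other hand, $c(g,s_t)/c(1,s_t)$ equals $dc(1,g,s_t)$ up to edge terms, which cancel in the product over $t$. Since $dc=(-1)^{\kappa\cup\kappa}$, the circuit $E(c,\kappa):=E_g(c,\kappa)$ does not depend on $g$. It is therefore a symmetric entangler.

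\begin{lem}\label{mu}
The formula $\mu_L(c,\kappa)=[E(c,\kappa)\cdot\omega_0]$ defines a natural homomorphism $\mu_L:\SH(G)\to\Ph(G)$.
\end{lem}
\begin{proof}
For $\xi_1,\xi_1'$ coming from $\kappa,\kappa'$, the summand in \eqref{Jmult} is $(\kappa\cup_1\kappa')(1,s_t)$. So $E$ is multiplicative for the product \eqref{product}, and Lemma \ref{entangler} gives additivity.

For a pair \eqref{null}, we have $\xi_1(e)=m(s_e)+dy(e)$ with $y(v)=m(1,s_v)$. The sign in \eqref{Jgauge} cancels the factor $(-1)^{m\cup dm}$. What remains is $\prod_t\sigma(s_t)^{\epsilon_t}J(m(s))$, a symmetric circuit. Thus $\mu_L$ is well defined.

Let $\varphi:H\to G$. Put controls $s_v\in G$ and $r_v\in H$ on the same Fermion modes. The circuit $E(\varphi^*c,\varphi^*\kappa)$ is $E(c,\kappa)$ evaluated at $\varphi(r)$ instead of $s$. Replace $s_v$ by $\varphi(r_v)$ one colour at a time. This writes the quotient of the two circuits as a circuit whose gates are flips of $E(c,\kappa)$. These flips are invariant, because $E(c,\kappa)$ commutes with $\beta$. So the quotient is a symmetric circuit for $H$, which proves naturality.
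\end{proof}

\subsection{Inequivalence of the model states}

The next proof computes the boundary anomaly of Else and Nayak \cite{EN}, and uses the Lieb--Schultz--Mattis argument of Kapustin and Sopenko \cite{KS}.

\begin{prop}\label{inj}
The map $\mu_L$ is injective, and $a\circ\mu_L=0$.
\end{prop}
\begin{proof}
Fix a horizontal line $\mathfrak l$ of the triangulation. Let $E_g^+$ be $E_g(c,\kappa)$ with the product over $t$, and the cochain $\xi_g$, restricted to the closed upper half-plane. For $v\in\mathfrak l$, let $\eta^v$ be the indicator of the two edges going down from $v$. Repeat the calculation leading to \eqref{Sigma}, with $y$ restricted to the closed upper half-plane. It gives
\begin{equation}\label{Rg}
R_g:=(E_1^+)^*E_g^+=D_g\,J\Bigl(\sum_{v\in\mathfrak l}\kappa(1,g,s_v)\eta^v\Bigr),
\end{equation}
where $D_g$ is a diagonal circuit on the triangles meeting $\mathfrak l$. If $\kappa=0$, then $R_g=\prod_{e\subset\mathfrak l}c(1,g,s_e)^{-\epsilon_e}$. Here $\epsilon_e=1$ if $e$ is ordered from left to right, and $\epsilon_e=-1$ otherwise.

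\medskip\noindent\underline{\it The index $a$.}
Different truncations of a circuit to a half-plane differ by a circuit in a strip. So, by \eqref{Rg}, the state patched from $E_g$ above $\mathfrak l$ and $E_1$ below $\mathfrak l$ is obtained from the vacuum by a circuit in a strip. After finitely many gates are removed, it is a product across a vertical line. Hence $a\circ\mu_L=0$.

\medskip\noindent\underline{\it An invariant boundary state.}
Suppose that $\mu_L(c,\kappa)=0$. After stacking, $E(c,\kappa)\cdot\omega_0=\omega_0\circ\gamma$ with $\gamma$ a symmetric LGA. Let $Y$ be the upper half-plane. By Lemma \ref{LR},
\[
\phi=\omega_0\circ\gamma^Y\circ\Ad E_1^+
\]
is a wall state for $\mathfrak l$. It is invariant under the action
\[
\tilde\beta_g=(\Ad E_1^+)^{-1}\beta_g\Ad E_1^+=\Ad R_g\circ\beta_g.
\]
Let $C$ be the right half-plane. Stacking with a second copy of $\phi$, on which $G$ acts trivially, we may assume $\nu(\phi,C)=0$. Then $\phi|_C$ is quasi-equivalent to a graded irreducible representation $\pi$.

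Choose $v_0\in\mathfrak l$ well inside $C$. Let $R_g'$ be the part of \eqref{Rg} from $v_0$ to the right. The automorphism $\beta'_g=\Ad R_g'\circ\beta_g$ of $\A_C$ agrees with $\tilde\beta_g$ outside a finite set. By Lemma \ref{disjoint}, it is implemented in $\pi$ by a homogeneous unitary $W_g$, of parity $m(g)$, say. Put $\zeta_{g,k}=\beta'_g\beta'_k(\beta'_{gk})^{-1}$. This is the identity outside a finite set $F$.

\medskip\noindent\underline{\it The class of $\kappa$.}
The cocycle identity gives
\[
\kappa(1,g,s_v)+\kappa(g,gk,s_v)+\kappa(1,gk,s_v)=\kappa(1,g,gk).
\]
Moreover, $d\sum_{v\ge v_0}\eta^v$ is the indicator of one triangle. So $\zeta_{g,k}$ multiplies the parity operator of that triangle by $(-1)^{\kappa(1,g,gk)}$, and fixes the other parity operators. For large $F$, it therefore multiplies the total parity $P_F$ by the same sign.

The grading of $\pi$ is $\pi(P_F)$ times an element of $\pi(\A_{C\setminus F})''$. The implementer $W_gW_kW_{gk}^*$ of $\zeta_{g,k}$ commutes with the second factor. Hence its parity is $\kappa(1,g,gk)$, that is,
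\[
\kappa(1,g,gk)=m(g)+m(k)+m(gk).
\]
Thus $\kappa$ is a coboundary. Multiplying by a pair \eqref{null}, we may assume $\kappa=0$.

\medskip\noindent\underline{\it The class of $c$.}
Now $dc=1$. The product defining $\zeta_{g,k}$ telescopes to $\Ad u(g,k)$, where $u(g,k)=c(1,g,gk,s_{v_0})$. Using $dc=1$ again,
\[
u(g,k)u(gk,l)=c(1,g,gk,gkl)\,\beta'_g(u(k,l))\,u(g,kl).
\]
By irreducibility, $W_gW_k=\sigma(g,k)\pi(u(g,k))W_{gk}$ for some phases $\sigma(g,k)$. Associativity of the $W_g$ gives
\[
c(1,g,gk,gkl)=\frac{\sigma(k,l)\sigma(g,kl)}{\sigma(g,k)\sigma(gk,l)}.
\]
So $c$ is a coboundary.
\end{proof}

\section{Reduction to the model states}\label{redsec}

\begin{thm}\label{reduction}
Let $\psi$ be an SPT state with $a_\psi=0$. Then $[\psi]\in\mu_L(\SH(G))$ for all sufficiently large $L$.
\end{thm}

\subsection{An overview}

We construct a symmetric controlled circuit $W$, of bounded depth and range $O(L)$, on $\psi$ stacked with ancillas. It has gates on the hexagons, on the edges and on the triangles. For every $s$, the circuit $W(s)$ takes $\psi$ locally close to the vacuum, apart from occupation numbers $\kappa(s_t)$. The remaining relative phases between configurations determine $c$. Proposition \ref{newton} then removes the error.

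All new target degrees of freedom carry the trivial representation. A controlled gate is invariant if $u(gs)=\beta_g(u(s))$. Since $G$ acts freely on configurations, it suffices to choose $u(s)$ on one representative of each orbit. All errors below are uniform in the position and in $s$, and tend to zero as $L\to\infty$.

\subsection{Hexagons and edges}

Fix a preparation $\alpha$ of $\psi$. Let $Y_v$ be the dual hexagon centred at $v$. The first gate at $v$ is an even unitary in $\A_{Y_v}$ which transforms states by composition with $(\alpha_{s_v}^{Y_v})^{-1}$. After this layer, the target state is the patched state \eqref{patch} for the hexagons.

For an edge $e=(u,v)$, let $B_e$ be the Euclidean ball of radius $L/10$ about its midpoint. Let $\phi^e$ be the state patched from $\alpha_{s_u}$ and $\alpha_{s_v}$ on the two half-planes bounded by the perpendicular bisector of $e$. By Proposition \ref{aindex}, its index $\nu$ is $a_\psi(s_u^{-1}s_v)=0$. Lemma \ref{cut} gives two ancillas and a gate on $B_e$, depending on $s_e$, which cut $\phi^e$ along the line containing $e$. These gates form the second layer.

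Let $Z_t$ be the set of sites in the triangle $t$.

\begin{lem}\label{triangles}
After these two layers, the target state on $Z_t$ is within $o(1)$ of a pure even state which depends only on $s_t$.
\end{lem}
\begin{proof}
Call a region \emph{nearly pure} for a pure even state if the restriction is within $o(1)$ of a pure even state. By Lemma \ref{pure}, this property passes to complements and to finite disjoint unions. Hence it also passes to differences of nested regions.

Let $o$ be the centre of $t$. Consider the three rays from $o$ through the midpoints of the edges of $t$. They bound three sectors, each containing one vertex $v$ of $t$. Let $\phi^t$ be the state patched from the $\alpha_{s_v}$ on these sectors. For $e\subset t$, let $K_e$ be the part outside $t$ of the $120^\circ$ sector at $o$ subtended by $e$. Then $Z_t$ and the three $K_e$ partition the lattice.

First apply the gate of $e$ to $\phi^e$. The half-plane beyond $e$ is then nearly pure, by Lemma \ref{cut}. The complement of $K_e$ in this half-plane is disjoint from $B_e$. Its points $x$ are at distance at least a constant times $L+|x-o|$ from the wall. So this complement is nearly pure by \eqref{vac}, and hence $K_e$ is nearly pure.

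Next, the patchings defining $\phi^e$ and $\phi^t$ agree outside the sector of the vertex opposite to $e$. Each $x\in K_e\cup B_e$ satisfies $|x-o|\ge L/6$, and is at distance at least $|x-o|/2$ from that sector. By Lemma \ref{LR}, the two states are within $o(1)$ on $K_e\cup B_e$. Thus, after the three edge gates are applied to $\phi^t$, every $K_e$ is nearly pure. So the complement $Z_t$ of their union is nearly pure.

Finally, the hexagonal patching agrees with that of $\phi^t$ within distance $L/10$ of $Z_t\cup\bigcup_{e\subset t}B_e$. Lemma \ref{LR} transfers the conclusion to the hexagonal patching.
\end{proof}

\subsection{Triangles}

Represent the pure state in Lemma \ref{triangles} by a homogeneous vector $\zeta_t(s_t)$, chosen equivariantly. Its parity $n_t(s_t)$ defines an element $n\in C^2(\Z_2)^G$. Add one Fermion mode on each triangle. The third layer consists of even gates taking
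\[
\zeta_t(s_t)\otimes|0\rangle\quad\text{to}\quad\Omega_{Z_t}\otimes|n_t(s_t)\rangle.
\]
Let $W$ be the product of the three layers. By Lemma \ref{pure},
\begin{equation}\label{product-state}
W(s)\cdot(\psi\otimes\omega_0)\approx\phi^0_s,
\end{equation}
where $\phi_s^0$ has occupations $n_t(s_t)$ on the new modes and is the vacuum elsewhere.

The hexagon $Y_v$ meets only the balls $B_e$ with $e\ni v$. Each $B_e$ lies in the two triangles containing $e$. Therefore a flip $T$ of $W$ at $v$ involves only the gates of $v$ and of the edges and triangles at $v$. It is tight, and supported on those six triangles.

Write $\Phi_s$ for the vector of $\phi_s^0$ on any finite union of triangles containing the support of the flips in question. By \eqref{product-state}, $T(s',s)\Phi_s$ is within $o(1)$ of a multiple of $\Phi_{s'}$. Since $T$ is even, it follows that $\int n=0$ for large $L$. By Lemma \ref{descent}(i), $n_t=\kappa(s_t)+(dm)_t$.

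Multiply the gate at $e$ by the $m_e$-th power of a product of two odd unitaries, one on each of its ancillas. This preserves invariance and Lemma \ref{triangles}, and changes $n$ by $dm$. Choosing the third layer again, we may assume that
\[
n_t(s_t)=\kappa(s_t).
\]

\subsection{Phases}

Let $T_0$ denote the flips of $J(\xi_1)$ for this $\kappa$. This circuit prepares exactly the target states $\phi_s^0$. For configurations differing within a star, let $\lambda(s',s)$ be the phase of
\[
\langle T_0(s',s)\Phi_s,\,T(s',s)\Phi_s\rangle .
\]
The modulus of this number tends to $1$. Both $T$ and $T_0$ are tight and are exact cocycles. So $\lambda$ is tight, and satisfies the cocycle identity up to $o(1)$. By Remark \ref{approxcocycle}, there is $D\in\cD$ such that the single-vertex flips of
\[
E=DJ(\xi_1)
\]
and those of $W$ agree on $\Phi_s$ up to $o(1)$.

We now make $E$ commute exactly with $\beta$. By \eqref{Sigma},
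\[
\beta_g(E)=z_gE,\qquad z_g=\beta_g(D)\Sigma_gD^{-1}\in\cD,
\]
and $g\mapsto z_g$ is a $1$-cocycle. The numbers $\langle\Phi_{s'},T(s',s)\Phi_s\rangle$ are invariant under $G$, because $W$ is symmetric. Hence all single-vertex flips of $z_g$ are within $o(1)$ of $1$.

The relations defining $\cD$, and the identity $z_{gk}=z_g\beta_g(z_k)$, each involve at most four single-vertex flips. So for large $L$ the small logarithms satisfy the same relations. Thus $z_g=e^{i\vartheta_g}$, with $\vartheta_g\in\cD(\mathbb R)$ and $\vartheta_{gk}=\vartheta_g+\beta_g\vartheta_k$. For $\bar\vartheta=|G|^{-1}\sum_k\vartheta_k$ we get $\vartheta_g=\bar\vartheta-\beta_g\bar\vartheta$. Replace $D$ by $De^{i\bar\vartheta}$. This changes the flips by $o(1)$ and makes every $z_g$ equal to $1$. So $E$ is now a symmetric entangler.

\begin{proof}[Proof of Theorem \ref{reduction}]
Since $z_g=1$, the cocycle $\Sigma$ is trivial in $H^1(G,\cD)$. By Lemma \ref{descent}(iii), $(-1)^{\kappa\cup\kappa}=dc_0$ for some $c_0$. Then $E\,E(c_0,\kappa)^*$ belongs to $\cD^G$. By Lemma \ref{descent}(ii), it equals $E(c_1,0)$ times a symmetric circuit, for some cocycle $c_1$. Therefore $[E\cdot\omega_0]=\mu_L(c_0c_1,\kappa)$.

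A ball of radius $RL$ contains a number of controls bounded independently of $L$. Hence \eqref{amp}, \eqref{product-state} and the agreement of the flips give
\[
W\cdot(\psi\otimes\omega_0)\approx E\cdot\omega_0.
\]
The state $E^*W\cdot(\psi\otimes\omega_0)$ thus satisfies the hypotheses of Proposition \ref{newton}. For large $L$ it is related to the vacuum by a symmetric LGA. Conjugating this LGA by $E$, as in Lemma \ref{entangler}, we obtain
\[
\psi\sim W\cdot(\psi\otimes\omega_0)\sim E\cdot\omega_0.\qedhere
\]
\end{proof}

\begin{cor}\label{kernel}
$\Ph(G)$ is a group. With $\mu=\mu_{10}$, there is a natural exact sequence
\[
0\to\SH(G)\xrightarrow{\ \mu\ }\Ph(G)\xrightarrow{\ a\ }H^1(G,\Z_2).
\]
\end{cor}
\begin{proof}
By Theorem \ref{reduction}, any finite subset of $\ker a$ lies in the image of a single $\mu_L$. So $|\ker a|\le|\SH(G)|$. By Proposition \ref{inj}, $\mu$ is a bijection onto $\ker a$. Twice any class lies in the group $\ker a$, so every class has an inverse.
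\end{proof}

\section{The Majorana phase}\label{majsec}

It remains to realize the values of $a$ and to identify the extension. We use the Majorana dimer decoration of \cite{TF,Ware}.

\begin{prop}\label{root}
$\Ph(\Z_2)\cong\Z_8$, and it has a generator prepared by a circuit.
\end{prop}
\begin{proof}
Let $G=\Z_2$, written additively, and $L=10$. Form a planar graph with a vertex $(t,e)$ for every triangle $t$ and edge $e\subset t$. A \emph{long} bond joins the two vertices with the same $e$. A \emph{short} bond joins any two vertices with the same $t$. Orient the bonds so that every face has an odd number of clockwise bonds. By Kasteleyn's lemma \cite{Kas}, the same is then true of every simple cycle with no vertex in its interior.

A configuration $s$ defines a perfect matching $M(s)$. It contains the long bond of $e$ if $s$ is constant on $e$. In each triangle on which $s$ is not constant, it contains the short bond between the two remaining vertices. The matching is unchanged by the action of $G$.

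Put a Majorana operator $\gamma_j$, with trivial $G$-action, on each vertex $j$. Let $\phi_s$ be the state with $i\gamma_j\gamma_k=1$ for every oriented bond $j\to k$ in $M(s)$. Each long bond is regarded as one mode, and $\phi_0$ is the vacuum.

\medskip\noindent\underline{\it Construction of the state.}
If $s,s'$ differ at one vertex $v$, the two matchings differ along one alternating cycle around $v$. This cycle has no interior vertices. Number its vertices $1,\dots,2n$. Then
\[
\prod_{j=1}^n i\gamma_{2j-1}\gamma_{2j}=-\prod_{j=1}^n i\gamma_{2j}\gamma_{2j+1},\qquad\gamma_{2n+1}=\gamma_1,
\]
and an odd number of bonds are oriented against the numbering. So $\phi_s$ and $\phi_{s'}$ have the same parity on the cycle. There is therefore an even unitary on the cycle taking one to the other. We choose it to depend only on the two matchings of the cycle.

Starting from $0$ and changing one colour at a time, these unitaries give a controlled circuit $E$ with $E(s)\cdot\omega_0=\phi_s$. Its transform under $G$ has the same target states. By Lemma \ref{compare}, the amplitudes differ by a finite-range cocycle. After controls are merged, this defines a $1$-cocycle of $G$ with values in $\cD$. It is a coboundary, by Lemma \ref{descent}(iii) and $H^4(\Z_2,\Uo)=0$. So $\rho=DE\cdot\omega_0$ is an SPT state for a suitable diagonal circuit $D$.

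\medskip\noindent\underline{\it Two copies.}
Let $s,r$ be the controls of $\rho\otimes\rho$. Replace $r_v$ by $s_v$ one colour at a time, using the same unitaries on the second copy. This is a symmetric controlled circuit, and it changes the target state to $\phi_s\otimes\phi_s$.

Combine the two copies $\gamma_j,\tilde\gamma_j$ into one mode with parity $i\gamma_j\tilde\gamma_j$. On a bond $(j,k)$ of $M(s)$,
\[
(i\gamma_j\tilde\gamma_j)(i\gamma_k\tilde\gamma_k)=-(i\gamma_j\gamma_k)(i\tilde\gamma_j\tilde\gamma_k)=-1.
\]
So an even gate turns the state of the bond into a single particle at a chosen end. For a long bond, choose the end in the triangle with $\epsilon_t=1$. A triangle with $\epsilon_t=1$ then holds three particles if $s_t$ is constant, and two otherwise. A triangle with $\epsilon_t=-1$ holds zero or one, respectively.

Add a mode on each triangle. An even gate returns the three old modes to their occupations for $s=0$, and leaves the new mode occupied exactly when $s_t$ is not constant. Undoing the gates on all long bonds returns the old modes to the vacuum. All these gates depend only on $M(s)$, so they are invariant.

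Let $x(g,k)=g+k$ be the nonzero $1$-cocycle, and put $\kappa=x\cup x$. The occupation of the new mode is $\kappa(s_t)+x(s_{t_0},s_{t_2})$. We remove the second term by the symmetric circuit $J(m)$, where $m=x$ on edges with colours $02$ and $m=0$ on the others.

Choose $c$ with $dc=(-1)^{\kappa\cup\kappa}$. Our state now has the same target states as $E(c,\kappa)\cdot\omega_0$. By Lemma \ref{compare}, it equals $D'E(c,\kappa)\cdot\omega_0$ for a diagonal circuit $D'$. Both states are invariant, so $D'$ is invariant. Since $H^3(\Z_2,\Uo)=\Z_2$, Lemma \ref{descent}(ii), after merging controls, shows that $D'^2$ is a symmetric circuit. Lemma \ref{entangler} gives
\[
4[\rho]=2\mu(c,\kappa).
\]
By \eqref{seq2}, $\SH(\Z_2)\cong\Z_4$. By \eqref{seq1}, $(c,\kappa)$ lies outside its subgroup of order two, so it is a generator. Thus $4[\rho]\ne0$. By Corollary \ref{kernel}, the order of $\Ph(\Z_2)$ divides $8$. Hence $[\rho]$ generates a cyclic group of order $8$.
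\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Identify $\SH(G)$ with its images in $\Ph(G)$ and $\BM(G)$. Let $\mathsf p=[\rho]$. As $\ker a$ has order four for $G=\Z_2$, we have $a(\mathsf p)\ne0$. Choose a generator $\mathsf b$ of $\BM(\Z_2)$. Both $2\mathsf p$ and $2\mathsf b$ generate $\SH(\Z_2)\cong\Z_4$. Replacing $\mathsf b$ by $-\mathsf b$ if necessary, we have $2\mathsf p=2\mathsf b$.

Regard $u\in H^1(G,\Z_2)$ as a homomorphism $G\to\Z_2$. By Corollary \ref{kernel} and naturality, every element of $\Ph(G)$ is uniquely of the form $z+u^*\mathsf p$ with $z\in\SH(G)$. In particular, it is represented by a state prepared by a circuit. Define
\[
h(z+u^*\mathsf p)=z+u^*\mathsf b.
\]
By \eqref{seq2}, this is a natural bijection.

To prove additivity, it suffices to show that the two elements
\[
u^*\mathsf p+v^*\mathsf p-(u+v)^*\mathsf p,\qquad u^*\mathsf b+v^*\mathsf b-(u+v)^*\mathsf b
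\]
of $\SH(G)$ agree. By naturality we may take $G=\Z_2^2$, with $u,v$ the coordinates. On each coordinate subgroup both elements vanish, because pullback by the trivial homomorphism is zero. On the diagonal subgroup they are $2\mathsf p$ and $2\mathsf b$, which are equal.

Finally, restriction to these three subgroups is injective on $\SH(\Z_2^2)$. By \eqref{seq1}, it is enough to check this on $H^2(\Z_2^2,\Z_2)$ and on $H^3(\Z_2^2,\Uo)$. The first has the basis $u^2,v^2,uv$. The second has the basis $(-1)^{u^3},(-1)^{v^3},(-1)^{u^2v}$. In both cases the restrictions are $(1,0,1)$, $(0,1,1)$, $(0,0,1)$, which are independent.
\end{proof}

Corollary \ref{hamcor} follows from Theorem \ref{main} and Lemma \ref{ham}.

\begin{proof}[Proof of Theorem \ref{spin}]
In a spin system every $\Theta_C$ is the identity, so $\nu=0$ and $a=0$. In Lemma \ref{cut} we use the purely even ancillas $\C^n$. All parities in Section \ref{redsec} then vanish, so we take $\kappa=m=0$ and add no Fermion modes. Lemma \ref{mu}, Proposition \ref{inj} and Theorem \ref{reduction} hold within spin systems, with $H^3(G,\Uo)$ in place of $\SH(G)$. The counting argument of Corollary \ref{kernel} shows that $c\mapsto[E(c,0)\cdot\omega_0]$ is an isomorphism.
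\end{proof}

\begin{rem}\label{exact}
For circuits, the function $f$ in Lemma \ref{LR} vanishes for large arguments. If $\psi$ is prepared by a circuit, all errors in Section \ref{redsec} are therefore exactly zero for large $L$, and Proposition \ref{newton} is not needed. Every other equivalence we constructed is a symmetric circuit. This proves both theorems with LGAs replaced by circuits.
\end{rem}

\appendix
\section{Basic notations}\label{notasec}

We write $\Ad u(A)=uAu^*$, and $B(x,r)$ for the set of sites within distance $r$ of $x$. The \emph{range} of a circuit is a bound on the distance by which it and its inverse enlarge supports. A locally bounded family of commuting gates of bounded diameter is tacitly arranged into finitely many layers. The space $\C^{n|n}$ has even and odd parts of dimension $n$.

All tensor products are graded, so even elements commute with elements of disjoint support. A state is \emph{even} if it is invariant under the grading. Its GNS space then carries a grading unitary. We abbreviate $\phi|_{\A_X}$ to $\phi|_X$. Equivalence, quasi-equivalence and disjointness of states refer to their GNS representations. Disjoint states have distance $2$, and pure states which are not disjoint are equivalent.

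\begin{lem}\label{disjoint}
Two even states whose restrictions outside a finite set have distance less than $2$ are not disjoint.
\end{lem}
\begin{proof}
Let $F$ be the finite set. The algebra is the ordinary tensor product of the matrix algebra $\A_F$ and its relative commutant. The latter is isomorphic to $\A_{F^c}$, by multiplying odd elements by the parity $P_F$. This isomorphism respects even states. So the restrictions to the relative commutant are not disjoint. Each state is quasi-equivalent to the product of the trace on $\A_F$ with that restriction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BDDC} A. Bols, W. De Roeck, M. De Wilde and B. de O. Carvalho, A complete classification of 2d symmetry protected states with symmetric entanglers, arXiv:2603.09959.
\bibitem{BO} C. Bourne and Y. Ogata, The classification of symmetry protected topological phases of one-dimensional fermion systems, Forum Math. Sigma 9 (2021).
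\bibitem{BHM} S. Bravyi, M. B. Hastings and S. Michalakis, Topological quantum order: stability under local perturbations, J. Math. Phys. 51 (2010).
\bibitem{BM} G. Brumfiel and J. Morgan, The Pontrjagin dual of 3-dimensional spin bordism, arXiv:1612.02860.
\bibitem{CGLW} X. Chen, Z.-C. Gu, Z.-X. Liu and X.-G. Wen, Symmetry protected topological orders and the group cohomology of their symmetry group, Phys. Rev. B 87 (2013).
\bibitem{CLV} X. Chen, Y.-M. Lu and A. Vishwanath, Symmetry-protected topological phases from decorated domain walls, Nat. Commun. 5 (2014).
\bibitem{CKR} Y.-A. Chen, A. Kapustin and D. Radi\v cevi\'c, Exact bosonization in two spatial dimensions and a new class of lattice gauge theories, Ann. Phys. 393 (2018).
\bibitem{EF} T. D. Ellison and L. Fidkowski, Disentangling interacting symmetry-protected phases of fermions in two dimensions, Phys. Rev. X 9 (2019).
\bibitem{EN} D. V. Else and C. Nayak, Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge, Phys. Rev. B 90 (2014).
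\bibitem{GJ} D. Gaiotto and T. Johnson-Freyd, Symmetry protected topological phases and generalized cohomology, JHEP (2019).
\bibitem{GW1} Z.-C. Gu and X.-G. Wen, Tensor-entanglement-filtering renormalization approach and symmetry-protected topological order, Phys. Rev. B 80 (2009).
\bibitem{GW2} Z.-C. Gu and X.-G. Wen, Symmetry-protected topological orders for interacting fermions, Phys. Rev. B 90 (2014).
\bibitem{KS} A. Kapustin and N. Sopenko, Anomalous symmetries of quantum spin chains and a generalization of the Lieb--Schultz--Mattis theorem, arXiv:2401.02533.
\bibitem{KSY} A. Kapustin, N. Sopenko and B. Yang, A classification of invertible phases of bosonic quantum lattice systems in one dimension, J. Math. Phys. 62 (2021).
\bibitem{KTTW} A. Kapustin, R. Thorngren, A. Turzillo and Z. Wang, Fermionic symmetry protected topological phases and cobordisms, JHEP 12 (2015) 052.
\bibitem{Kas} P. W. Kasteleyn, Dimer statistics and phase transitions, J. Math. Phys. 4 (1963).
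\bibitem{K} Y. Kubota, Stable homotopy theory of invertible gapped quantum spin systems I: Kitaev's $\Omega$-spectrum, arXiv:2503.12618.
\bibitem{M} T. Matsui, Split property and fermionic string order, arXiv:2003.13778.
\bibitem{MO} A. Moon and Y. Ogata, Automorphic equivalence within gapped phases in the bulk, J. Funct. Anal. 278 (2020).
\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young, Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems, Contemp. Math. 717 (2018).
\bibitem{O} Y. Ogata, An invariant of symmetry protected topological phases with on-site finite group symmetry for two-dimensional Fermion systems, arXiv:2110.04672.
\bibitem{O2} Y. Ogata, An $H^3(G,\mathbb T)$-valued index of symmetry-protected topological phases with on-site finite group symmetry for two-dimensional quantum spin systems, Forum Math. Pi 9 (2021).
\bibitem{O3} Y. Ogata, 2-d Fermionic SPT with CRT symmetry, arXiv:2212.09038.
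\bibitem{S} N. Sopenko, An index for two-dimensional SPT states, J. Math. Phys. 62 (2021).
\bibitem{TF} N. Tarantino and L. Fidkowski, Discrete spin structures and commuting projector models for two-dimensional fermionic symmetry-protected topological phases, Phys. Rev. B 94 (2016).
\bibitem{WG} Q.-R. Wang and Z.-C. Gu, Towards a complete classification of symmetry-protected topological phases for interacting fermions in three dimensions and a general group supercohomology theory, Phys. Rev. X 8 (2018).
\bibitem{Ware} B. Ware, J. H. Son, M. Cheng, R. V. Mishmash, J. Alicea and B. Bauer, Ising anyons in frustration-free Majorana-dimer models, Phys. Rev. B 94 (2016).
\end{thebibliography}
\end{document}
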